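\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathcal K}
\newcommand{\D}{\mathcal D}
\newcommand{\N}{\mathcal N}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\jt}{\langle t\rangle}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\im}{\operatorname{Im}}

\title[Stability of subsonic flows past an obstacle]{Concerning the dynamical stability of subsonic flows past an obstacle in $3$-dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

In this paper we prove that the classical steady subsonic flows past a body in $\R^3$ are stable under time-dependent irrotational perturbations, provided that they do not trap sound. For a general gas we obtain stability for exponentially long times, and for the Chaplygin gas we obtain it for all time. The steady flow is not assumed to be small. We also show that trapping depends on the flow and not just on the body. The flow past a strictly convex body of revolution is nontrapping at low Mach number, but close to the sonic limit it traps sound and the decay estimates fail.

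The steady flows were constructed by Finn and Gilbarg \cite{FG} and, up to the sonic limit, by Dong and Ou \cite{DO}. As far as we know, the long time results for the unsteady equations outside a body all concern perturbations of a gas at rest. Godin \cite{G} determined the lifespan of radial flows outside a ball, and Ren and Xin \cite{RX} studied almost global existence for quasilinear Neumann problems outside star-shaped bodies. Li and Yin \cite{LY} proved global existence for the Chaplygin gas outside a convex body. For the planar case and further references see \cite{HYY}.

In those works the linearized operator is the flat d'Alembertian. Around a steady flow it is a large perturbation of it, with noncompactly supported coefficients and no rotational symmetry. Moreover, the usual Morawetz multipliers do not have a sign under the Neumann condition. We therefore use local energy decay only for the fixed linearized operator, where we can afford to lose derivatives. At the top order we subtract a solution of the linearized equation which removes the large commutators. Local energy estimates were used to absorb commutators in \cite{KSS2} and \cite{BH}, and the idea of paying for a loss of derivatives by using fewer weighted vector fields comes from \cite{MS}.

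We now describe the results precisely. Let $\K\subset\R^3$ be a smooth compact body with connected exterior $\D$, and let $\nu$ be the unit normal pointing into $\D$. Let the pressure $p(\rho)$ be smooth, with $p'>0$. The irrotational Euler equations for the velocity $\nabla\Phi$ are
\begin{equation}\label{euler}
\begin{cases}
\p_t\rho+\dv(\rho\nabla\Phi)=0,\\
\p_t\Phi+\frac12|\nabla\Phi|^2+\int_1^\rho p'(y)\,\frac{dy}{y}=0,\\
\p_\nu\Phi=0\quad\text{on }\p\D .
\end{cases}
\end{equation}
A \emph{subsonic flow} is a time-independent solution $\Phi_0\in C^\infty(\overline\D)$ with the following properties. Its velocity $v=\nabla\Phi_0$ tends to $Ue_1$, $U\ge0$, at infinity, its density $\rho_0$ tends to a positive limit, and $\sup|v|/c<1$, where $c=\sqrt{p'(\rho_0)}$.

The \emph{sound rays} of the flow are the generalized bicharacteristics of
\[(\tau+v\cdot\xi)^2-c^2|\xi|^2\]
on $\R\times\overline\D$, in the sense of \cite{MSj} and \cite[\S24.3]{H}, parametrized by $t$. The flow is \emph{nontrapping} if for every $R$ there is a $T_R$ such that no ray stays in $|x|\le R$ for a time $T_R$.

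We write $\Phi=\Phi_0+\phi$ and $\p=(\p_t,\nabla)$. The data $(\phi,\p_t\phi)|_{t=0}=(\phi_0,\phi_1)$ are called \emph{admissible} if they are smooth on $\overline\D$, vanish for $|x|>R$ with $R$ fixed, and are compatible to infinite order. The last condition means that all the functions $\p_t^k\phi(0,\cdot)$ computed from the equation have vanishing normal derivative.

\begin{theorem}\label{thm1}
Let $\Phi_0$ be a nontrapping subsonic flow. There are an integer $N_0$ and constants $\e_0,c_0,C>0$ so that, if the data are admissible and
\begin{equation}\label{data}
\|\phi_0\|_{H^{N_0}(\D)}+\|\phi_1\|_{H^{N_0-1}(\D)}\le\e\le\e_0,
\end{equation}
then \eqref{euler} has a unique smooth solution for $0\le t<T_\e=\exp(c_0/\e)$, and
\begin{equation}\label{decay}
|\p\phi(t,x)|+|\p^2\phi(t,x)|\le C\e(1+t)^{-1},\qquad 0\le t<T_\e,\quad x\in\D .
\end{equation}
\end{theorem}

For a polytropic gas with no obstacle, shocks can form on this time scale \cite{CM}. We do not prove a corresponding upper bound here. For the Chaplygin gas there is no restriction on the time.

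\begin{theorem}\label{thm2}
If $p(\rho)=-1/\rho$, then Theorem \ref{thm1} holds with $T_\e=\infty$.
\end{theorem}

Our other results concern the nontrapping hypothesis. Let $r=|x|$.

\begin{theorem}\label{thm3}
Suppose that $\K$ is star-shaped, that is, $x\cdot\nu\ge0$ on $\p\D$. Then a subsonic flow is nontrapping if
\begin{equation}\label{crit}
|v-r\p_rv|<c-r\p_rc\quad\text{on }\overline\D .
\end{equation}
This holds whenever $\sup|v|$ is smaller than a constant depending only on $\K$ and $p$.
\end{theorem}

\begin{theorem}\label{thm4}
Let $p=\rho^\gamma/\gamma$ with $\gamma>1$, and let $\K$ be a body of revolution about the $x_1$-axis with positive Gauss curvature. There is an $M_*<1$ so that every axisymmetric subsonic flow with $\sup|v|/c>M_*$ has the following property. If $R$ is large, there is no choice of $N_0$, $\e_0$, $C$, $\sigma>0$ and $T_\e\to\infty$ for which all admissible data satisfying \eqref{data} give solutions with
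\begin{equation}\label{weak}
|\p\phi(t,x)|\le C\e(1+t)^{-\sigma},\qquad 0\le t<T_\e .
\end{equation}
If $\K$ is a ball, the same is true as soon as $|v|^2/c^2>2/(\gamma+3)$ on the equator.
\end{theorem}

By \cite{DO}, subsonic flows exist with any value of $\sup|v|/c$ in $[0,1)$, and by uniqueness they are axisymmetric when $\K$ is. Thus both regimes occur for each body in Theorem \ref{thm4}. For a ball in air, $\gamma=7/5$, the equatorial threshold is a Mach number of about $0.674$. Theorem \ref{thm4} rules out decay, but it does not assert that solutions break down.

Stable trapping between a boundary and a metric was studied in \cite{DMST}, and sound modes bound to a vortex around a cylinder were found in \cite{MaS}. The use of quasimodes to obstruct decay goes back to Ralston \cite{R}.

\section{Main estimates}

We write $\|\cdot\|$ for the norm of $L^2(\D)$ and $S_T=[0,T]\times\D$, and we fix $s=5/4$. Greek indices run from $0$ to $3$, and repeated indices are summed. We let $\chi$ be a smooth function which vanishes near $\K$ and equals one for large $|x|$. Recall that
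\[\|\jx^{-1}u\|+\|u\|_{L^6}\lesssim\|\nabla u\|\]
holds with no boundary condition on $\dot H^1(\D)$, the completion of the smooth functions of bounded support.

We first need the decay of the steady flow (cf.\ \cite{FG}).

\begin{lemma}\label{far}
For a subsonic flow, $|\nabla^j(v-Ue_1)|\le C_j\jx^{-3-j}$.
\end{lemma}

\begin{proof}
Let $\varphi=\Phi_0-Ux_1$. Each $\p_k\varphi$ tends to zero and solves the uniformly elliptic equation
\begin{equation}\label{diff}
\p_i(a^{ij}\p_ju)=0,\qquad a^{ij}=\rho_0(\delta_{ij}-c^{-2}v_iv_j).
\end{equation}
The Green function of such an equation is comparable to $1/r$ by \cite{LSW}, so the maximum principle gives $\nabla\varphi=O(r^{-1})$.

By rescaled interior estimates, a bound $\nabla\varphi=O(r^{-k})$ implies $\nabla^{j+1}\varphi=O(r^{-k-j})$, and hence $a^{ij}(\infty)\p_i\p_j\varphi=O(r^{-2k-1})$. After a linear change of variables, $\chi\varphi$ is therefore a Newtonian potential plus a constant. Taking $k=1$ gives $\nabla\varphi=O(r^{-7/4})$. Taking $k=7/4$ gives $\varphi=C_1+C_2/r+O(r^{-2})$ in the new variables. The mass flux through large spheres vanishes, so $C_2=0$. Interior estimates finish the proof.
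\end{proof}

Next we put the equation for $\phi$ in a normal form. Bernoulli's law expresses $\rho$ as a function of $\xi=(\xi_0,\xi')=\p\Phi$. Let $G^{\alpha\beta}(\xi)$ be the Hessian of $p(\rho(\xi))$, so that
\begin{equation}\label{G}
G^{\alpha\beta}(\xi)\omega_\alpha\omega_\beta=\frac{\rho}{p'(\rho)}\Bigl((\omega_0+\xi'\cdot\omega')^2-p'(\rho)|\omega'|^2\Bigr).
\end{equation}
Then \eqref{euler} reads $G^{\alpha\beta}(\p\Phi)\p_\alpha\p_\beta\Phi=0$. With $g=G(\p\Phi_0)$ and $h=g-G(\p\Phi_0+\p\phi)$, this becomes
\begin{equation}\label{eq}
P\phi=\N:=h^{\alpha\beta}(x,\p\phi)\p_\alpha\p_\beta\phi+b(x,\p\phi),\qquad P=\p_\alpha g^{\alpha\beta}\p_\beta .
\end{equation}
Here $b$ vanishes to second order at $\p\phi=0$ and contains a factor $\nabla v$.

To remove the cross term at infinity, we use a localized Prandtl--Glauert--Lorentz transformation. Let $c_\infty=\lim c$, and replace $t$ by $t'=t+\theta(x)$, where
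\[\theta=\frac{Ux_1}{c_\infty^2-U^2}\,\theta_0(\delta\log\jx).\]
Here $\theta_0$ is smooth, increases from $0$ to $1$ on $[1,2]$ and is constant elsewhere. For small $\delta$, $\theta$ vanishes near $\K$ and near the support of the data. Moreover,
\[1+v\cdot\nabla\theta-c|\nabla\theta|\ge1-\frac U{c_\infty+U}-O(\delta)>0,\]
so the level sets of $t'$ are uniformly spacelike. After also rescaling each coordinate, and dropping the prime, we have an equation of the form \eqref{eq} with the following properties.

\begin{itemize}
\item[(a)] The matrix $g$ is independent of $t$. Both $g^{00}$ and $(a^{ij})=(-g^{ij})$ are uniformly positive, and $g=\operatorname{diag}(1,-1,-1,-1)+O(\jx^{-3})$.
\item[(b)] We have $h(x,0)=0$ and $h(x,\xi)=h_\infty(\xi)+O(\jx^{-3}|\xi|)$, while $b=O(\jx^{-4}|\xi|^2)$. These bounds, and the one in (a), may be differentiated, and each $x$-derivative gains a factor $\jx^{-1}$.
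\item[(c)] The boundary condition is $B\phi=0$, where $B=\nu_ia^{ij}\p_j$, and $\nu_ig^{i0}=0$. If $B\phi=Bw=0$, then $\nu_i(g-h)^{i\beta}\p_\beta w=0$ on $\p\D$.
\end{itemize}

Property (c) holds because, in the original variables, $\nu_iG^{i\beta}(\p\Phi)\p_\beta w=-\rho\,\p_\nu w$ whenever $\p_\nu\Phi=0$. The rays are still nontrapping.

By finite propagation speed, $\phi$ vanishes between the old and the new initial surfaces. On its support we have $|x|\lesssim1+\min(t,t')$, so $1+t$ and $1+t'$ are comparable there. It therefore suffices to prove Theorems \ref{thm1} and \ref{thm2} in the new variables, which we use until the end of \S4.

Let $A=-\p_ia^{ij}\p_j$, so that
\begin{equation}\label{PA}
P=g^{00}\p_t^2+2g^{0j}\p_j\p_t+(\p_jg^{0j})\p_t+A .
\end{equation}
If $Bw=0$, we have the energy identity
\begin{equation}\label{en}
\frac d{dt}\,\frac12\int_\D\bigl(g^{00}|\p_tw|^2+a^{ij}\p_iw\,\overline{\p_jw}\bigr)\,dx=\operatorname{Re}\int_\D Pw\,\overline{\p_tw}\,dx .
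\end{equation}

We shall use two elliptic estimates. In the second, $\|F\|_Y$ is any one of
\[\|F\|,\qquad\|\jx^{-s}F\|,\qquad\|F\|_{\rm ul}=\sup_y\|F\|_{L^2(\D\cap\{|x-y|<1\})}.\]

\begin{lemma}
If $u(x)$ and $w(t,x)$ are smooth with bounded spatial support, and $Bu=Bw=0$, then
\begin{gather}
\|\nabla^2u\|\lesssim\|Au\|,\label{ell1}\\
\sum_{|\alpha|\le j}\|\p^\alpha\p w\|_Y\lesssim\sum_{k\le j}\|\p\p_t^kw\|_Y+\sum_{|\alpha|\le j-1}\|\p^\alpha Pw\|_Y .\label{ell2}
\end{gather}
\end{lemma}

\begin{proof}
Local elliptic regularity and Poincar\'e's inequality bound the $H^{i+1}$ norm of $\nabla u$ on a ball by the $H^i$ norm of $Au$ and the $L^2$ norm of $\nabla u$ on a larger ball. Apply this to $\p_t^kw$ and use \eqref{PA}. Induction on the number of spatial derivatives gives \eqref{ell2}.

Far from $\K$, the operator $A$ is a small perturbation of $-\Delta$, with its first order part controlled by Hardy's inequality. Hence, for some $R$,
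\[\|\nabla^2u\|\lesssim\|Au\|+\|\nabla u\|_{L^2(|x|<R)} .\]
If \eqref{ell1} failed, compactness would give a nonconstant $u$ with $Au=0$, $Bu=0$, $\nabla^2u\in L^2$ and $\nabla u\in L^6$. Then $\Delta(\chi u)\in\jx^{-1}L^2\subset\dot H^{-1}$. By Liouville's theorem, $u$ differs from an element of $\dot H^1$ by a constant. Testing the equation against this element gives $\nabla u=0$, a contradiction.
\end{proof}

We turn to the resolvent. Let $P_\lambda=e^{-i\lambda t}Pe^{i\lambda t}$, and suppose that
\begin{equation}\label{res}
-1\le\im\lambda<0,\qquad u\in H^2(\D),\qquad Bu=0,\qquad P_\lambda u=F .
\end{equation}
Set $\nabla_\lambda u=(\lambda u,\nabla u)$ and
\[\|u\|_X=\|\jx^{-s}u\|+\|\jx^{-s}\nabla_\lambda u\|,\qquad M^2=\|\jx^sF\|\,\|u\|_X .\]
Applying \eqref{en} to $e^{i\lambda t}u$ gives
\begin{equation}\label{flux}
|\im\lambda|\,\|\nabla_\lambda u\|^2\lesssim M^2 .
\end{equation}
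The next lemma is a form of the exterior estimate of Metcalfe, Sterbenz and Tataru \cite{MST}. What matters is that the error term contains no derivatives of $u$.

\begin{lemma}\label{ext}
There are $R_0$ and $C_0$ so that, if \eqref{res} holds, $R_0\le R<R'\le2R$ and $|\lambda|R\ge C_0$, then
\begin{equation}\label{exte}
\int_{r>R'}\Bigl(\frac Rr\Bigr)^{5/2}|\nabla_\lambda u|^2\,dx\le CR^{-2}\int_{R<r<R'}|u|^2\,dx+CRM^2 .
\end{equation}
The constant $C$ depends only on $P$ and $R'/R$.
\end{lemma}

\begin{proof}
Let $\chi_0$ be smooth and nondecreasing, with $\chi_0=0$ on $[0,1]$ and $\chi_0=1$ on $[R'/R,\infty)$. Put
\[f=\chi_0(r/R)\bigl(2-(R/r)^{3/2}\bigr),\qquad\varrho=\tfrac14\chi_0(r/R)R^{3/2}r^{-5/2}.\]
Then $f'\ge6\varrho$, $f/r\ge4\varrho$ and $fr^{-4}\le8R^{-3}\varrho$. Let
\[\mathbf n=-g^{\alpha j}\frac{x_j}r\p_\alpha,\qquad Z=f\mathbf n,\qquad q=\tfrac12\dv Z-\varrho .\]
For real $w$, with $Q=g^{\alpha\beta}\p_\alpha w\p_\beta w$, we have
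\begin{align*}
Pw\,(Zw+qw)&=\p_\alpha J^\alpha+I+\tfrac12(Pq)w^2,\\
J^\alpha&=g^{\alpha\beta}\p_\beta w\,(Zw+qw)-\tfrac12Z^\alpha Q-\tfrac12g^{\alpha\beta}\p_\beta q\,w^2,\\
I&=-g^{\alpha\beta}\p_\alpha Z^\gamma\,\p_\beta w\p_\gamma w+\tfrac12(Zg^{\alpha\beta})\p_\alpha w\p_\beta w+\varrho Q .
\end{align*}
Since $\mathbf n=\p_r+O(r^{-3})\p$, we get, for large $R_0$,
\[I=f'(\mathbf nw)^2+\frac fr\bigl(|\nabla w|^2-(\p_rw)^2\bigr)+\varrho Q+O(fr^{-4})|\p w|^2\ge\tfrac12\varrho|\p w|^2 .\]

For $R<r<R'$ we have $|Pq|\le CR^{-3}$. For $r>R'$ we have $q=2/r+O(R^{3/2}r^{-5/2})$. As $1/r$ is harmonic, it follows that $|Pq|\lesssim\varrho R^{-2}\le C_0^{-2}\varrho|\lambda|^2$ there, with a constant independent of $R'$. Also $|J^0|\le C(|\p w|^2+r^{-2}w^2)$.

Add the identities for the real and imaginary parts of $e^{i\lambda t}u$, and integrate over $\D$ at $t=0$. The term $\p_tJ^0$ contributes $2|\im\lambda|\int J^0$, which is $O(M^2)$ by \eqref{flux} and Hardy's inequality. The left side is also $O(M^2)$. For large $C_0$, the term $(Pq)w^2$ is absorbed by $I$ where $r>R'$. Multiplying by $R$ gives \eqref{exte}.
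\end{proof}

\begin{proposition}\label{resprop}
There is an integer $\ell_0\ge2$ so that \eqref{res} implies
\[\|u\|_X\lesssim\langle\lambda\rangle^{\ell_0}\|\jx^sF\| .\]
\end{proposition}

\begin{proof}
We treat large $|\lambda|$ first. Take $R=R_0$, which we may assume is so large that $\K\subset\{r<R\}$. Let $T$ be the escape time $T_{4R}$, and set
\begin{gather*}
O=(-1,T+2)\times(\overline\D\cap\{r<4R\}),\qquad O_1=O\cap\{r>3R\},\\
O_0=(0,1)\times(\D\cap\{r<2R\}).
\end{gather*}
Consider the Fr\'echet space of weak solutions $V\in H^1(O)$ of $PV=0$, $BV=0$ such that $\p_t^jV\in L^2(O_1)$ for all $j$. Since $A$ is elliptic, each such $V$ is smooth in $O_1$.

By the theorem of Melrose and Sj\"ostrand \cite{MSj}, the boundary wave front set of a solution of this Neumann problem is a union of maximally extended generalized bicharacteristics. Every ray through $\overline{O_0}$ enters $O_1$ before it leaves $O$. Thus $V$ is smooth near $\overline{O_0}$, and the closed graph theorem gives an $m\ge1$ such that
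\begin{equation}\label{obs}
\|V\|_{H^2(O_0)}\lesssim\|V\|_{H^1(O)}+\sum_{j\le m}\|\p_t^jV\|_{L^2(O_1)} .
\end{equation}

Let $z$ vanish for $t\le-2$ and solve $Pz=\eta(t)e^{i\lambda t}F$, $Bz=0$. Here $\eta$ is smooth, with $\eta=0$ for $t\le-2$ and $\eta=1$ for $t\ge-1$. By \eqref{en}, $\|\p_t^jz\|_{H^1(O)}\lesssim|\lambda|^j\|F\|$. Applying \eqref{obs} to $V=e^{i\lambda t}u-z$ gives
\begin{equation}\label{hf}
|\lambda|\,\|\nabla_\lambda u\|_{L^2(r<2R)}\lesssim\|u\|_X+|\lambda|^m\|u\|_{L^2(3R<r<4R)}+|\lambda|^m\|F\| .
\end{equation}
Now apply Lemma \ref{ext} successively with the radii $2^{j/m}R$, $0\le j\le m$. Each step gains a factor $|\lambda|^{-1}$, so
\[|\lambda|^m\|u\|_{L^2(2R<r<4R)}\lesssim\|u\|_X+|\lambda|^mM .\]
The lemma with $R'=2R$ also gives $\|u\|_X\lesssim\|\nabla_\lambda u\|_{L^2(r<2R)}+M$. Combining these with \eqref{hf},
\[\|u\|_X\lesssim|\lambda|^{-1}\|u\|_X+|\lambda|^m(M+\|F\|).\]
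This proves the estimate for large $|\lambda|$, with $\ell_0=2m$.

For bounded $\lambda$ we use Agmon's compactness argument \cite{Ag}. If the estimate fails, there are $\lambda_k\to\lambda$ and $u_k$ with $\|u_k\|_X=1$ and $\|\jx^sF_k\|\to0$. By elliptic regularity, $\jx^{-s}\nabla^2u_k$ is bounded in $L^2$, and a subsequence converges in $H^2_{\rm loc}(\overline\D)$. The limit $u$ satisfies $P_\lambda u=0$ and $Bu=0$.

Since $2s<3$, property (a) shows that $G_k=(-\Delta-\lambda_k^2)(\chi u_k)$ converges in $\jx^{-s}L^2$. We also have
\[\chi u_k=\frac{e^{-i\lambda_k|x|}}{4\pi|x|}*G_k .\]
This kernel and its gradient are $O(|x|^{-1}+|x|^{-2})$. By Hardy's inequality, convolution with $|x|^{-1}+|x|^{-2}$ maps $\jx^{-s}L^2$ to $\jx^sL^2$. Dominated convergence now gives $\|u\|_X=1$. We obtain a contradiction by showing that $u=0$.

If $\im\lambda<0$, this follows from \eqref{flux}. If $\lambda=0$, then $\chi u$ is the Newtonian potential of an element of $\dot H^{-1}$. So $u\in\dot H^1$, and $Au=0$, $Bu=0$ force $u=0$.

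Finally, let $\lambda$ be real and nonzero. Passing to the limit in \eqref{exte} gives
\[\int_{2R<r<4R}|\nabla_\lambda u|^2\,dx\le CR^{-2}\int_{R<r<2R}|u|^2\,dx\]
for all large $R$. Hence $\jx^j\nabla_\lambda u\in L^2$ for every $j$. In addition,
\[|a^{ij}\p_i\p_ju+\lambda^2u|\lesssim\jx^{-1}(|u|+|\nabla u|),\qquad\nabla a^{ij}=O(\jx^{-4}).\]
By \cite[Theorem 17.2.8]{H}, a rapidly decreasing solution of such an inequality in a connected neighborhood of infinity vanishes identically.
\end{proof}

We can now prove the local energy estimate. Put $\ell=\ell_0+2$.

\begin{theorem}\label{led}
Let $w$, $F_1$ and $F_2$ be smooth for $t\le T$, vanish for $t\le0$, and have bounded spatial support. If $Pw=F_1+F_2$ and $Bw=0$, then, uniformly in $T$,
\begin{multline*}
\sup_{t\le T}\|\p w(t)\|+\|\jx^{-s}\p w\|_{L^2(S_T)}\\
\lesssim\sum_{j\le\ell}\Bigl(\int_0^T\|\p_t^jF_1\|\,dt+\|\jx^s\p_t^jF_2\|_{L^2(S_T)}\Bigr).
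\end{multline*}
\end{theorem}

\begin{proof}
By \eqref{en}, it suffices to bound the second term on the left.

Suppose first that $F_1=0$. Extend $F_2$ past $t=T$, by a higher order reflection and a cutoff, with comparable norms up to order $\ell_0$. This does not change $w$ for $t\le T$. For $-1\le\im\lambda<0$, the transform $\int e^{-i\lambda t}w\,dt$ satisfies \eqref{res}. Proposition \ref{resprop} and Plancherel's theorem give the bound, with $\ell_0$ in place of $\ell$, upon letting $\im\lambda\to0$.

In general, let $\psi$ solve $\square\psi=\chi F_1$ in $\R^3$ with zero data, where $\square=\p_t^2-\Delta$. The estimates of Keel, Smith and Sogge (see \cite{KSS}, \cite[\S2]{DMSZ} and \cite[Lemma 2.2]{SS}) give, for fixed $R$,
\[\|\jx^{-s}\p\p_t^j\psi\|_{L^2([0,T]\times\R^3)}+\|\p_t^j\psi\|_{L^2([0,T]\times\{r<R\})}\lesssim\int_0^T\|\p_t^jF_1\|\,dt .\]
We also have $\|\p_t^jF_1\|_{L^2(S_T)}\lesssim\sum_{i\le j+1}\int_0^T\|\p_t^iF_1\|\,dt$. So \eqref{ell2} for $\square$ controls $\jx^{-s}\p^2\p_t^j\psi$ in $L^2(S_T)$ for $j\le\ell_0$. Finally, $w-\chi\psi$ satisfies the boundary condition, and
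\[P(w-\chi\psi)=F_2+(1-\chi^2)F_1-[\square,\chi]\psi-(P-\square)(\chi\psi).\]
Since $2s<3$, the first case applies to this equation.
\end{proof}

\section{Almost global existence for a general gas}

We use the standard local theory, which follows from \cite{Sch} near $\K$, from \cite[Chapter 6]{H2} elsewhere, and from finite propagation speed. Small admissible data give a unique smooth solution for $0\le t\le1$, with Sobolev norms comparable to those of the data. This solution continues as long as $\p\phi$ remains small in a fixed Sobolev norm. Thus we only need a priori estimates.

Let $\{\Gamma\}$ consist of the vector fields
\[\chi(x)(x_i\p_j-x_j\p_i),\qquad L=t\p_t+\chi(x)\,x\cdot\nabla .\]
They preserve the boundary condition. Each $[\p_\alpha,\Gamma]$ is a combination of the $\p_\beta$ with coefficients that are independent of $t$, and constant for large $|x|$. By (a),
\[P\Gamma=\hat\Gamma P+\mathcal R,\]
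where $\hat L=L+2$, and $\hat\Gamma=\Gamma$ for the rotations. Here $\mathcal R$ stands for any second order operator with no zero order term whose coefficients are independent of $t$ and are symbols of order $-3$ in $x$.

These commutators are not small, so we count each $\Gamma$ as $\kappa=2\ell+3$ derivatives. Set
\[N=20\kappa,\qquad N_1=N/2+2\kappa+4,\qquad N_0=N+\ell+4 .\]
Define
\[|\phi|_m=\sum_{|\alpha|+\kappa|\mu|\le m}|\p^\alpha\Gamma^\mu\p\phi|,\]
which is zero if $m<0$. The order of the factors does not matter, up to constants. Let
\begin{gather*}
E_m(t)=\bigl\||\phi|_m(t)\bigr\|,\qquad D(t)=\bigl\||\phi|_{N/2+1}(t)\bigr\|_{L^\infty},\\
K_m(T)=\bigl\|\jx^{-s}|\phi|_m\bigr\|_{L^2(S_T)},\qquad I_m(T)=\sum_{k+\kappa|\mu|\le m}\int_0^T\|\p_t^k\Gamma^\mu\N\|\,dt .
\end{gather*}
By \eqref{data}, $E_{N+\ell+2}(t)\lesssim\e$ for $0\le t\le1$. Throughout this section and the next we assume that
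\begin{equation}\label{small}
E_{N_1}(t)\le\delta_0,\qquad0\le t\le T,
\end{equation}
for a small fixed $\delta_0$. By Sobolev's inequality, $D\lesssim\delta_0$.

Let $\mathcal W_m$ be the set of functions $w=\p_t^k\Gamma^\mu\phi$ with $k+\kappa|\mu|\le m$. Each of them satisfies $Bw=0$ and
\begin{equation}\label{comm}
Pw=\p_t^k\hat\Gamma^\mu\N+R_w,\qquad R_w=\sum_{|\mu'|<|\mu|}\mathcal R\,\p_t^k\Gamma^{\mu'}\phi .
\end{equation}
In particular,
\begin{equation}\label{Rw}
|\p^\alpha R_w|\lesssim\jx^{-3}|\phi|_{m+|\alpha|+1-\kappa},\qquad w\in\mathcal W_m .
\end{equation}
In each term produced by differentiating $\N$, at most one factor carries more than half of the derivatives. Therefore
\begin{equation}\label{tame}
|\p^\alpha\Gamma^\mu\N|\lesssim D\,|\phi|_{m+1},\qquad|\alpha|+\kappa|\mu|\le m\le N .
\end{equation}
The only term here that involves $m+1$ derivatives of $\p\phi$ is the one in which they all fall on $\p^2\phi$. So we also have
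\begin{equation}\label{top}
|\p_t^k\hat\Gamma^\mu\N-h^{\alpha\beta}\p_\alpha\p_\beta w|\lesssim D\,|\phi|_N,\qquad w=\p_t^k\Gamma^\mu\phi\in\mathcal W_N .
\end{equation}

Apply \eqref{ell2} to $\Gamma^\mu\phi$ with $j=m-\kappa|\mu|$. By \eqref{Rw} and \eqref{tame}, the source terms are bounded by $D|\phi|_m+|\phi|_{m-\kappa}$. Absorbing the first of these and using induction on $m$, we get
\begin{equation}\label{red}
\bigl\||\phi|_m\bigr\|_Y\lesssim\sum_{w\in\mathcal W_m}\|\p w\|_Y,\qquad m\le N .
\end{equation}

The first proposition says that the energy inequality of Minkowski space survives.

\begin{proposition}\label{energy}
If \eqref{small} holds, then
\begin{gather}
E_m(T)+K_m(T)\lesssim\e+I_{m+\ell}(T),\qquad m\le N-\ell-1,\label{low}\\
E_N(T)\le C\e\exp\Bigl(C\int_0^TD(t)\,dt\Bigr).\label{high}
\end{gather}
\end{proposition}

\begin{proof}
Let $\eta(t)$ be smooth, with $\eta=0$ for $t\le1/2$ and $\eta=1$ for $t\ge1$. For $w\in\mathcal W_m$, apply Theorem \ref{led} to $\eta w$, with $F_2=\eta R_w$ and with the remaining terms in $F_1$. The terms supported in $t\le1$ contribute $O(\e)$. By \eqref{Rw} and \eqref{red},
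\[E_m(T)+K_m(T)\lesssim\e+I_{m+\ell}(T)+K_{m+\ell+1-\kappa}(T).\]
Since $\kappa>\ell+1$, induction on $m$ gives \eqref{low}. With \eqref{tame} it follows that
\begin{equation}\label{Lam}
K_{N-\ell-1}(T)\lesssim\Lambda(T):=\e+\int_0^TDE_N\,dt .
\end{equation}

Now let $w\in\mathcal W_N$. Let $z$ solve $Pz=\eta R_w$, $Bz=0$, with $z=0$ for $t\le0$. Apply Theorem \ref{led} to $z$ and $\p_tz$, and then use \eqref{ell2}. The term $\|\eta R_w(t)\|$ which arises is controlled by Sobolev's inequality in $t$. By \eqref{Rw}, \eqref{Lam} and the choice of $\kappa$,
\begin{equation}\label{z}
\|\p z(t)\|+\|\p^2z(t)\|\lesssim K_{N+\ell+2-\kappa}(t)=K_{N-\ell-1}(t)\lesssim\Lambda(t).
\end{equation}

The function $y=w-z$ satisfies $By=0$. By \eqref{comm} and \eqref{top},
\[\bigl|\p_\alpha\bigl((g-h)^{\alpha\beta}\p_\beta y\bigr)\bigr|\lesssim(1-\eta)|R_w|+D\bigl(|\phi|_N+|\p z|+|\p^2z|\bigr).\]
Multiply the equation by $\p_ty$ and integrate. The boundary term vanishes by (c), and $\p_th=O(D)$. Hence
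\[\|\p y(T)\|\lesssim\e+\int_0^TD(E_N+\Lambda)\,dt .\]
By \eqref{z}, \eqref{red} and the definition of $\Lambda$, the same bound holds for $E_N(T)+\Lambda(T)$. Gronwall's inequality gives \eqref{high}.
\end{proof}

The decay estimate adapts an argument of Klainerman and Sideris \cite{KS}. Let $\zeta=\zeta_0(r/\delta t)$, where $\zeta_0$ is smooth, equals one on $[0,1]$ and vanishes on $[2,\infty)$.

\begin{proposition}\label{pointwise}
Assume \eqref{small}. There are $\delta>0$ and $t_0$ so that, for $m\le N-2\kappa-3$,
\begin{gather}
\bigl\||\phi|_m(t)\bigr\|_{L^\infty}\lesssim\jt^{-1}E_{m+2\kappa+3}(t),\label{sup}\\
\|\zeta\p^2w\|+\|\zeta\jx^{-1}\p w\|\lesssim t^{-1}E_{m+\kappa}(t),\qquad w\in\mathcal W_m,\quad t\ge t_0 .\label{int}
\end{gather}
In particular, $D\lesssim\jt^{-1}E_{N_1}$.
\end{proposition}

\begin{proof}
Take $t_0=t_0(\delta)$ so large that $\chi=1$ for $r\ge\delta t_0/2$. For $t\le t_0$, \eqref{sup} is Sobolev's inequality. So let $t\ge t_0$ and $w\in\mathcal W_m$.

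Writing $t\p_t=L-\chi x\cdot\nabla$ and using Hardy's inequality, we get
\[t\|\zeta\p_t\p w\|\le CE_{m+\kappa}+C\delta t\|\zeta\p^2w\|,\qquad t\|\jx^{-4}\p_tw\|\le CE_{m+\kappa}.\]
By \eqref{ell1} applied to $\zeta w$, and Hardy's inequality again,
\[t\|\zeta\nabla^2w\|\le Ct\|\zeta Aw\|+C_\delta E_m .\]
Here $C$ is independent of $\delta$. Use \eqref{PA}, and fix $\delta$ small enough to absorb the term $C\delta t\|\zeta\p^2w\|$. The Hardy and Sobolev inequalities for $\zeta\p w$ then give
\[t\bigl(\|\zeta\p^2w\|+\|\zeta\jx^{-1}\p w\|+\|\zeta\p w\|_{L^6}\bigr)\lesssim E_{m+\kappa}+t\|\zeta Pw\| .\]
By \eqref{comm}, $t\|\zeta R_w\|$ is bounded by the left side for functions containing fewer $\Gamma$'s. So \eqref{tame} and induction on $|\mu|$ show that the left side is
\begin{equation}\label{int2}
\lesssim(1+tD)E_{m+\kappa}.
\end{equation}
This holds for all $m\le N-\kappa$.

For $r\ge\delta t/2$, Sobolev's inequality on $[r-1,r+1]\times S^2$ gives $|\p w|\lesssim r^{-1}E_{m+2\kappa+1}$. Together with the $L^6$ bound, this yields
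\[t\|\p w\|_{\rm ul}\lesssim(1+tD)E_{m+2\kappa+1}.\]
Use this with $m+2$ in place of $m$. By \eqref{red} and Sobolev's inequality,
\[t\bigl\||\phi|_m\bigr\|_{L^\infty}\lesssim(1+tD)E_{m+2\kappa+3}.\]
Taking $m=N/2+1$ and using \eqref{small}, we find that $tD\lesssim\delta_0$. This and \eqref{int2} prove the proposition.
\end{proof}

We can now prove Theorem \ref{thm1}. Let $C$ be the constant in \eqref{high}, and suppose that $E_N\le4C\e$ on $[0,T]$. For small $\e$, \eqref{small} holds, and Proposition \ref{pointwise} gives $D\le C'\e\jt^{-1}$. Then \eqref{high} gives
\[E_N(T)\le C\e\exp\bigl(C''\e\log(2+T)\bigr)\le2C\e,\]
provided that $T\le\exp(c_0/\e)$ with $c_0$ small. By continuity, the solution exists up to this time with $E_N\le2C\e$. The bound for $D$ contains \eqref{decay}, and the proof is complete.

\section{Global existence for the Chaplygin gas}

If $p=-1/\rho$, Bernoulli's law gives $p'(\rho)=1+2\xi_0+|\xi'|^2$. The derivative of
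\[(\omega_0+\xi'\cdot\omega')^2-p'(\rho)|\omega'|^2\]
with respect to $\xi$, in the direction $\omega$, is then identically zero. By \eqref{G}, the linear part $Q^{\alpha\beta\gamma}\xi_\gamma$ of $h_\infty^{\alpha\beta}(\xi)$ satisfies the null condition: $Q^{\alpha\beta\gamma}\omega_\alpha\omega_\beta\omega_\gamma=0$ for null $\omega$. This is unaffected by the change of variables in \S2, which is linear for large $|x|$.

\begin{lemma}\label{null}
If \eqref{small} holds and $k+\kappa|\mu|\le m:=N_1+\ell$, then
\[\|\p_t^k\Gamma^\mu\N(t)\|\lesssim\jt^{-3/2}E_N(t)^2 .\]
\end{lemma}

\begin{proof}
We may assume that $t\ge t_0$. Note that $m+3\kappa\le N$. The cubic and higher order terms are bounded by $D^2|\phi|_{m+1}$, which is acceptable by Proposition \ref{pointwise}.

For $r\le\delta t$, the quadratic terms are bounded by sums of
\[|\p w_1|\bigl(|\p^2w_2|+\jx^{-1}|\p w_2|\bigr),\qquad w_1,w_2\in\mathcal W_m .\]
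By \eqref{sup} and \eqref{int}, these contribute $O(t^{-2}E_N^2)$.

Now let $\delta t\le r\lesssim t$. By (b), the terms coming from $h-h_\infty$ and $b$ are $O(t^{-3}D|\phi|_{m+1})$. The vector fields preserve the null condition \cite[\S6.6]{H2}. What remains is therefore a sum of null forms
\[Q(w_1,w_2)=Q^{\alpha\beta\gamma}\p_\gamma w_1\,\p_\alpha\p_\beta w_2,\qquad w_1,w_2\in\mathcal W_m .\]
In each of these, one factor carries an angular derivative or $\p_t+\p_r$. Since $t(\p_t+\p_r)=L+(t-r)\p_r$,
\begin{equation}\label{nf}
t|Q(w_1,w_2)|\lesssim|\Gamma w_1||\p^2w_2|+|\p w_1|\bigl(|\Gamma\p w_2|+|t-r||\p^2w_2|\bigr).
\end{equation}

By \cite[Lemma 2.1]{DMSZ},
\[\sup_{r>R}\|u(r\,\cdot)\|_{L^2(S^2)}\lesssim R^{-1/2}\|\nabla u\|_{L^2(r>R)} .\]
With Sobolev's inequality on $S^2$, this gives $|\Gamma w_1|\lesssim t^{-1/2}E_{m+3\kappa}$. In the present region, the pointwise inequalities of \cite[Lemma 2.3]{KS} give
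\[|t-r||\p^2w_2|\lesssim\sum_{|\mu|\le1}|\p\Gamma^\mu w_2|+t|\square w_2|\lesssim|\phi|_{m+\kappa}.\]
The last step uses $|\square w_2|\lesssim(r^{-3}+D)|\phi|_{m+1}$. Inserting these bounds and \eqref{sup} into \eqref{nf} proves the lemma.
\end{proof}

Suppose now that $E_{N_1}\le C_1\e$ on $[0,T]$, where $C_1$ is a large constant. Then $D\lesssim C_1\e\jt^{-1}$, so \eqref{high} gives $E_N(t)\lesssim\e\jt^{1/8}$ for small $\e$. By Lemma \ref{null},
\[I_{N_1+\ell}(T)\lesssim\e^2\int_0^\infty\jt^{-5/4}\,dt\lesssim\e^2 .\]
Hence \eqref{low} gives $E_{N_1}\le C(\e+\e^2)\le\frac12C_1\e$. The solution is therefore global and satisfies \eqref{decay}. This proves Theorem \ref{thm2}.

\section{Some nontrapping and trapping flows}

In this section we return to the original variables.

\begin{proof}[Proof of Theorem \ref{thm3}]
By symmetry, we may assume that a ray lies on $\tau=-H$, where $H=c|\xi|+v\cdot\xi$. Since $\tau$ is constant along the ray, we may normalize so that $|\xi|\approx1$. Along the Hamilton flow of $H$,
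\[\frac d{dt}(x\cdot\xi)=(c-r\p_rc)|\xi|+(v-r\p_rv)\cdot\xi .\]
By \eqref{crit}, this is bounded below by a positive constant for $r\le R$.

Since $v\cdot\nu=0$, a reflection adds a positive multiple of $\nu$ to $\xi$, and gliding adds a nonnegative multiple of $\nu$ to $\dot\xi$. Neither can decrease $x\cdot\xi$. So $x\cdot\xi$ grows at least linearly while $r\le R$, and this bounds the time spent there.

If $\sup|v|$ is small, the steady equation is a small perturbation of Laplace's equation. Rescaled elliptic estimates give $r|\nabla v|\lesssim\sup|v|$. As $c$ is a smooth function of $|v|^2$, \eqref{crit} follows.
\end{proof}

We turn to Theorem \ref{thm4}. Let $(x_1,\varpi,\vartheta)$ be cylindrical coordinates. We have $c^2=1-\frac{\gamma-1}2|v|^2$, and we set
\[W=c^2-|v|^2=1-\tfrac{\gamma+1}2|v|^2,\qquad V=\frac{\sqrt W}{\varpi},\qquad V_0=\min_{\p\D}V .\]
The flow is sonic where $|v|=v_*:=(2/(\gamma+1))^{1/2}$.

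Let $k>0$ be the curvature of the meridians of $\p\D$. Since $v$ is irrotational and tangent to the meridians, $\p_\nu|v|^2=-2k|v|^2$. Hence
\begin{equation}\label{dV}
\p_\nu\log V=k\,\frac{1-W}W-\frac{\p_\nu\varpi}\varpi\quad\text{on }\p\D .
\end{equation}
We shall show that $V$ has a well at the boundary, in the sense that
\begin{equation}\label{well}
\p_\nu V>0\quad\text{on}\quad\Sigma=\{x\in\p\D:\ V(x)=V_0\}.
\end{equation}
On $\Sigma$ we have $W=V_0^2\varpi^2$, so \eqref{dV} gives \eqref{well} if $V_0$ is small enough.

For a ball, which we may take to be the unit ball, the right side of \eqref{dV} is $W^{-1}-2$. The condition $|v|^2/c^2>2/(\gamma+3)$ is equivalent to $W<1/2$. If it holds on the equator, then $W\le V_0^2<1/2$ on $\Sigma$, which gives \eqref{well}.

For a general body, \eqref{well} follows from the next lemma.

\begin{lemma}
$V_0\to0$ as $\sup|v|/c\to1$.
\end{lemma}

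\begin{proof}
Otherwise there is a sequence of flows with $\sup|v|\to v_*$ and $W\ge\delta\varpi^2$ on $\p\D$, for some $\delta>0$. On $\p\D$ we also have $|v_1|\le C\varpi|v|$. These two bounds give $|v_1|\le v_*-\delta'$ on $\p\D$, with $\delta'>0$ fixed.

The components of $v$ solve \eqref{diff}. If $v_1<U$ on all of $\p\D$, comparison with the Green function would give $U-v_1\gtrsim1/r$, contrary to Lemma \ref{far}. So $U\le\max_{\p\D}v_1$. The maximum principle now shows that
\begin{equation}\label{v1}
|v_1|\le v_*-\delta'\quad\text{in }\D ,
\end{equation}
and that $|v|$ attains its maximum on $\p\D$. Since $W\ge\delta\varpi^2$ there, the maximum points converge to a pole $e$ along a subsequence.

Let $\pi=|v|^2/2$ and $\mathcal L=c^2\Delta-v_iv_j\p_i\p_j$. The steady equation is $c^2\Delta\Phi_0=v\cdot\nabla\pi$. Differentiating it along $v$ gives
\[\mathcal L\pi=c^2|\nabla v|^2+|\nabla\pi|^2+(\gamma-1)c^{-2}(v\cdot\nabla\pi)^2\ge v_*^2|\nabla v|^2 .\]
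Put $\alpha=1+\max k$, let $\beta$ be large, and let $y$ be a maximum point in $\overline\D$ of
\[\Psi=\pi+\alpha\operatorname{dist}(x,\K)-\beta|x-e|^2 .\]
We have $\Psi(y)\ge v_*^2/2-o(1)$ and $\operatorname{dist}(y,\K)\le|y-e|$. So, far out in the sequence,
\[|y-e|\le2\alpha/\beta,\qquad|v(y)|^2\ge v_*^2-C/\beta,\]
with $C$ independent of $\beta$.

If $y\in\p\D$, then $\p_\nu\Psi(y)\ge1-C\beta|y-e|^2>0$, which is impossible. Thus $y$ is an interior maximum, and $|\nabla v(y)|^2\lesssim\mathcal L\pi(y)\lesssim\beta$. By axisymmetry,
\[v_2^2+v_3^2\le\varpi^2|\nabla v|^2\le C/\beta\quad\text{at }y .\]
Therefore $v_1(y)^2\ge v_*^2-C/\beta$. For large $\beta$, this contradicts \eqref{v1}.
\end{proof}

It remains to show that \eqref{well} rules out \eqref{weak}. By \eqref{well}, $\Sigma$ has a bounded axisymmetric neighborhood $\mathcal U$ in $\overline\D$, away from the axis, such that $V>V_0$ on $\overline{\mathcal U}\setminus\Sigma$. Choose an axisymmetric $\zeta\in C_0^\infty(\mathcal U)$ with $\zeta=1$ near $\Sigma$ and $\p_\nu\zeta=0$. Then choose $\delta>0$ so that $V\ge V_0+4\delta$ on $\mathcal U\cap\{\zeta\ne1\}$.

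For real $\lambda$, the quadratic form of $P_\lambda$ is
\[Q_\lambda(u)=\int\rho_0\bigl(|\nabla u|^2-c^{-2}|i\lambda u+v\cdot\nabla u|^2\bigr)\,dx .\]
We restrict it to the $H^1$ closure of the functions $e^{im\vartheta}\tilde u(x_1,\varpi)$ in $C_0^\infty(\mathcal U)$. These need not vanish on $\p\D$. Let $\nabla'$ be the gradient in $(x_1,\varpi)$, and let $|\xi|_*^2=|\xi|^2-c^{-2}|v\cdot\xi|^2$. Completing the square gives
\begin{equation}\label{sq}
Q_\lambda(u)=\int\rho_0\Bigl(\bigl|\nabla'u-i\lambda W^{-1}vu\bigr|_*^2+W^{-1}(m^2V^2-\lambda^2)|u|^2\Bigr)\,dx .
\end{equation}

The lowest eigenvalue of $Q_\lambda$ is continuous in $\lambda$ and positive at $\lambda=0$. For large $m$ it is negative at $\lambda=m(V_0+\delta)$. To see this, test \eqref{sq} with a fixed narrow bump near a circle of $\Sigma$, multiplied by $e^{im\vartheta+i\lambda\omega\cdot(x_1,\varpi)}$, where $\omega$ is the value of $W^{-1}v$ on that circle. Consequently there are $\lambda\in(0,m(V_0+\delta))$ and $u$ with
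\[\|u\|=1,\qquad P_\lambda u=0\ \text{ in }\mathcal U,\qquad\p_\nu u=0\ \text{ on }\mathcal U\cap\p\D .\]

For real axisymmetric $f$, we have $Q_\lambda(fu)=\int\rho_0|\nabla f|_*^2|u|^2\,dx$. If $f$ is supported where $V\ge V_0+2\delta$, then \eqref{sq} gives $m\|fu\|\lesssim\|u\nabla f\|$. Iterating with nested cutoffs shows that $u=O(m^{-\infty})$ in $L^2$ on $\mathcal U\cap\{V\ge V_0+3\delta\}$. By elliptic regularity, $w=e^{i\lambda t}\zeta u$ then satisfies $\p_\nu w=0$ and, uniformly in $t$,
\[\|Pw(t)\|=O(m^{-\infty}),\qquad\|w(t)\|_{H^j}\lesssim m^j,\qquad\|\nabla w(t)\|\gtrsim m .\]

Let $\eta$ be smooth, with $\eta=0$ for $t\le-1$ and $\eta=1$ for $t\ge-1/2$. Put $F=[P,\eta]w$, and let $\psi$ solve $P\psi=F$, $\p_\nu\psi=0$, with $\psi=0$ for $t\le-1$. By \eqref{en},
\begin{equation}\label{close}
\|\p(\psi-w)(t)\|\le C_jm^{-j}(1+t),\qquad t\ge0,
\end{equation}
for every $j$.

Now solve \eqref{euler} with the source $-\e\operatorname{Re}F$ in the first equation, and with $\Phi=\Phi_0$ for $t\le-1$. For fixed $m$, as $\e\to0$, we have $\e^{-1}\phi\to\operatorname{Re}\psi$ smoothly on bounded time intervals. The source vanishes for $t\ge-1/2$. So the data of $\phi$ at $t=0$ are admissible, with $R$ independent of $m$, and their norm in \eqref{data} is $O(\e m^{N_0+2})$. The same holds for the imaginary parts.

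If \eqref{weak} were true, letting $\e\to0$ would give
\[|\p\psi(t,x)|\lesssim m^{N_0+2}(1+t)^{-\sigma},\qquad t\ge0 .\]
At $t=m^{(N_0+3)/\sigma}$, this and \eqref{close} give $\|\nabla w(t)\|=O(m^{-1})$, since $w$ is supported in the bounded set $\mathcal U$. This contradicts $\|\nabla w(t)\|\gtrsim m$, and Theorem \ref{thm4} is proved.

\end{document}
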